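\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\Sz}{\mathfrak S}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\nf}{\infty}
\newcommand{\wh}{\widehat}
\newcommand{\ls}{\lesssim}
\allowdisplaybreaks

\begin{document}

\title[The multilinear H\"ormander multiplier theorem]{The H\"ormander multiplier theorem: The complete multilinear case, with endpoints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all indices for which a H\"ormander condition in the Sobolev space $L^r_s(\R^{mn})$, $1<r<\nf$, implies that an $m$-linear multiplier operator maps $H^{p_1}\times\cdots\times H^{p_m}$ to $L^p$. We do the same for the Besov spaces $B^s_{r,q}$, $r>1$, where the critical smoothness is often attained, and for the Lorentz--Sobolev spaces $L^{mn/s,1}_s$. For $L^2\times L^2\to L^1$ boundedness, exactly $\max\{n/2,2n/r\}$ derivatives in the Besov scale suffice if and only if $q\le1$ and $r\ne4$.
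\end{abstract}

\maketitle

\section{Introduction}

Let $m\ge2$. A bounded function $\si$ on $(\R^n)^m$ defines an $m$-linear operator on Schwartz functions by
$$
T_\si(f_1,\dots,f_m)(x)=\int_{\R^{mn}}\si(\vec\xi\,)\wh f_1(\xi_1)\cdots\wh f_m(\xi_m)e^{2\pi ix\cdot(\xi_1+\cdots+\xi_m)}\,d\vec\xi .
$$
Let $0<p_1,\dots,p_m\le\nf$ and $1/p=1/p_1+\cdots+1/p_m$. Fix a smooth function $\wh\Psi$ supported in $\{1/2\le|\vec\xi\,|\le2\}$ with $\sum_{k\in\Z}\wh\Psi(2^{-k}\vec\xi\,)=1$ for $\vec\xi\ne0$. For a function space $B$ on $\R^{mn}$ put $\|\si\|_{[B]}=\sup_k\|\si(2^k\cdot)\wh\Psi\|_B$. We call $B$ \emph{admissible} for $(p_1,\dots,p_m)$ if
\begin{equation}\label{adm}
\|T_\si(f_1,\dots,f_m)\|_{L^p(\R^n)}\le C\|\si\|_{[B]}\prod_{j=1}^m\|f_j\|_{H^{p_j}(\R^n)}
\end{equation}
for all bounded $\si$ and all Schwartz functions $f_j$ for which the right side is finite. Here $H^{p_j}$ is the Hardy space, understood as $L^{p_j}$ when $1<p_j\le\nf$, and $L^p$ is replaced by $BMO$ when $p=\nf$.

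The theory of these operators goes back to Coifman and Meyer \cite{CM}. The question of which Sobolev spaces $L^r_s$ are admissible was first studied by Tomita \cite{T} for $r=2$ and by Grafakos and Si \cite{GS} for $1<r\le2$. The case $r\le2$ is now well understood: see \cite{LHH} for $L^2_s$, and \cite{MT,GMNT,Park,GP1} for Sobolev spaces of product type. All these results require more than $mn/2$ derivatives in total.

To use fewer derivatives one must take $r>2$, and there much less is known. Grafakos, He, and Honz\'ik \cite{GHH} proved by wavelet methods that $L^r_s$ is admissible for $L^2\times L^2\to L^1$ when $s>\max\{n/2,2n/r\}$, and they found necessary conditions for every $m$. By interpolation, Grafakos and Nguyen \cite{GN} then settled the case $m=2$, $r\ge2$, $p_1,p_2>1$, apart from the boundary of the range. For $m\ge3$, Grafakos, He, Honz\'ik, and Park \cite{GHHP} treated the point $p_1=\cdots=p_m=2$, assuming $s>\max\{(m-1)n/2,mn/r\}$.

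Limiting cases with $s=mn/r$ and $r\le2$ were considered in \cite{T2,FT,GP2}; see also \cite{MT2}. For linear multipliers on $L^p$, $1<p<\nf$, the other limiting case is $s=n|1/p-1/2|>n/r$. There the Besov space $B^s_{r,1}$ suffices, by a theorem of Seeger \cite{Se}, while $L^r_s$ does not, by an example of Slav\'ikov\'a \cite{Sl}.

In this paper we solve the problem for all $m\ge2$ and all exponents, including the limiting cases. Put $1/p_0=1-1/p$, a number that may be zero or negative, and define
$$
\rho=\min\{r,2\},\qquad s_0=s_0(r)=n\sum_{j=0}^m\Big(\frac1\rho-\frac1{p_j}\Big)_+,\qquad s_*=\max\Big\{s_0,\frac{mn}r\Big\}.
$$

\begin{thm}\label{Sob}
Let $1<r<\nf$ and $s>0$. Then $L^r_s(\R^{mn})$ is admissible if and only if $s>s_*$.
\end{thm}

For $r\le2$ the sufficiency is essentially known \cite{LHH,GP1}. For $r\ge2$ and $p\le2$, the inequality $s\ge s_0$ is the system of necessary conditions in \cite[Theorem 3]{GHH}. Thus these conditions, made strict and combined with $s>mn/r$, are sufficient for every $m$. For example, $s_0=(m-1)n/2$ whenever $r,p_1,\dots,p_m\ge2\ge p$.

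We deduce Theorem~\ref{Sob} from our main result, which describes what happens at $s=s_*$ in the finer Besov scale. Set
$$
J=\Big\{j\in\{0,\dots,m\}:\ \frac1{p_j}\ge\frac1\rho\Big\},\qquad \frac1{p_J}=\sum_{j\in J}\frac1{p_j}.
$$
Note that $p_J\le\rho\le2$ when $J\neq\emptyset$.

\begin{thm}\label{Bes}
Let $1<r\le\nf$, $0<q\le\nf$, and $s>0$. The space $B^s_{r,q}(\R^{mn})$ is admissible if $s>s_*$ and is not admissible if $s<s_*$. For $s=s_*$ it is admissible if and only if one of the following holds:
\begin{enumerate}
\item[(a)] $q\le1$, and either $s_0<mn/r$ or $J=\emptyset$;
\item[(b)] $s_0>mn/r$, $J\ne\emptyset$, $p_j\ne r$ for all $j\in J$, and
$$
q\le p_J\ \text{ if }p_J<2,\qquad q\le1\ \text{ if }p_J=2 .
$$
\end{enumerate}
\end{thm}

In the setting of \cite[Theorem 1]{GHH}, this says that $B^s_{r,q}(\R^{2n})$ with $s=\max\{n/2,2n/r\}$ is admissible for $L^2\times L^2\to L^1$ exactly when $q\le1$ and $r\ne4$.

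Another consequence concerns the Lorentz--Sobolev norm $\|h\|_{L^{r,1}_s}=\|(I-\Delta)^{s/2}h\|_{L^{r,1}}$. Grafakos and Park \cite{GP2} proved that $L^{mn/s,1}_s$ is admissible for $mn/2<s<mn$ and certain $p_j$. They asked about the remaining $p_j$ and about $s\le mn/2$.

\begin{cor}\label{Lor}
Let $0<s<mn$. Then $L^{mn/s,1}_s(\R^{mn})$ is admissible if and only if $s>s_0(mn/s)$.
\end{cor}

We do not use wavelets. At a single scale we rely on the Young and Hausdorff--Young inequalities. A local $L^2$ estimate of this kind was proved by Kato, Miyachi, and Tomita \cite{KMT} for symbols of type $S_{0,0}$; see also \cite{GHHP}. The main task is to sum over all scales without loss, and this rests on Lemma~\ref{crit}. Along the way we use the stopping argument familiar from martingale inequalities \cite{Bu} and the large subsets of cubes of Frazier and Jawerth \cite{FJ}. The counterexamples add up lacunary families of single-scale examples, as in \cite{Sl}. One of them exploits the quadratic modulation symmetry that is well known for the bilinear Hilbert transform.

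\section{Preliminaries}

We write $\D_\nu$ for the dyadic cubes in $\R^n$ of side length $\ell(Q)=2^\nu$, $M$ for the uncentered maximal operator over cubes, and $M_tF=M(|F|^t)^{1/t}$. On $\R^n$ or $\R^{mn}$, fix a smooth $\eta$ that equals $1$ for $|y|\le1/2$ and $0$ for $|y|\ge1$. Let $S_\nu h=(\eta(2^{-\nu}\cdot)\wh h)^\vee$, $\Delta_0=S_0$, and $\Delta_\la=S_\la-S_{\la-1}$ for $\la\ge1$. Then
$$
\|h\|_{B^s_{r,q}}=\big\|\{2^{\la s}\|\Delta_\la h\|_{L^r}\}_{\la\ge0}\big\|_{\ell^q}.
$$
We have the embeddings \cite{Tr}
\begin{equation}\label{emb}
B^{s'}_{r,\nf}\subset B^s_{r,q}\quad(s'>s),\qquad B^s_{r,\rho}\subset L^r_s\subset B^s_{r,\nf}\quad(1<r<\nf).
\end{equation}

\subsection*{Reduction to $p<2$}
Suppose that $2\le p\le\nf$. Then $1\le p_0\le2$, and $p_i>2$ for some $i\ge1$ because $m\ge2$. By duality, \eqref{adm} is equivalent to
$$
\Big|\int T_\si(f_1,\dots,f_m)f_0\,dx\Big|\ls\|\si\|_{[B]}\prod_{j=0}^m\|f_j\|_{H^{p_j}}.
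$$
Exchanging $f_0$ and $f_i$ composes $\si$ with the linear involution that replaces $\xi_i$ by $-(\xi_1+\cdots+\xi_m)$. This preserves $\|\si\|_{[B]}$ up to constants, since all our spaces $B$ are stable under linear changes of variables and multiplication by $C_0^\nf$ functions. The new operator has target $L^{p_i'}$ with $1\le p_i'<2$, and our statements are symmetric in $p_0,\dots,p_m$. \emph{Hence we may assume that $p<2$.} In this case $0\notin J$ and
\begin{equation}\label{s0}
\frac{s_0}n=\sum_{j=1}^m\max\Big\{\frac1{p_j},\frac1\rho\Big\}-\frac1{\rho'}.
\end{equation}

\subsection*{Littlewood--Paley estimates}
For $\delta>0$ let $D_\delta h=\sum_{|\beta|\le n}\delta^{-|\beta|}|\partial^\beta h|$. Given $\phi\in C_0^\nf(\R^n)$ and $k\in\Z$, put
$$
f_k=(\phi(2^{-k}\cdot)\wh f\,)^\vee,\qquad f_k^*(x)=\sup_{y\in P}D_{2^k}f_k(y)\quad\text{for }x\in P\in\D_{-k}.
$$
We call $\phi$ \emph{annular} if $0\notin\operatorname{supp}\phi$. The following inequalities are standard; see \cite{St,Tr}. In them and in the lemmas of this section and the next, $p$ is a free exponent unless stated otherwise.
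\begin{align}
\|\{M_tF_k\}\|_{L^p(\ell^v)}&\ls\|\{F_k\}\|_{L^p(\ell^v)},&&t<p<\nf,\ t<v\le\nf,\label{FS}\\
\|\{f_k^*\}\|_{L^p(\ell^\nf)}&\ls\|f\|_{H^p},&&0<p\le\nf,\label{H1}\\
\|\{f_k^*\}\|_{L^p(\ell^2)}&\ls\|f\|_{H^p},&&0<p<\nf,\ \phi\text{ annular}.\label{H2}
\end{align}
Also, for finitely many Schwartz functions $g_k$ with $\wh g_k$ supported where $|\xi|\approx2^k$,
\begin{equation}\label{H3}
\Big\|\sum_kg_k\Big\|_{L^p}\ls\Big\|\sum_kg_k\Big\|_{H^p}\ls\|\{g_k\}\|_{L^p(\ell^2)},\qquad0<p<\nf .
\end{equation}

\subsection*{Adapted families}
From now on $(k,\la)$ runs over a finite subset of $\Z\times\{0,1,2,\dots\}$, and no constant depends on this subset. A family $G=\{G_{k,\la}\}$ of nonnegative functions is \emph{adapted} if $G_{k,\la}$ is constant on each $Q\in\D_{\la-k}$. An example is $\{\A^t_{k,\la}F_k\}$, where
$$
\A^t_{k,\la}F(x)=\Big(\frac1{|Q|}\int_{5Q}|F|^t\Big)^{1/t},\qquad x\in Q\in\D_{\la-k}.
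$$
For adapted $G$ we write $g\prec G$ if $|Q|^{-1/2}\|g_{k,\la}\|_{L^2(Q)}\le G_{k,\la}$ on every $Q\in\D_{\la-k}$.

In $\ell^a(\ell^b)$ the inner norm is taken in $\la$ and the outer one in $k$. A \emph{weight} is a family of numbers $w_{k,\la}\ge0$ with $\sum_\la w_{k,\la}\le1$ for each $k$. The space $\ell^v(w)$ is the Lebesgue space of the measure with masses $w_{k,\la}$.

\begin{lm}\label{stop}
Let $0<p<2$, and let $\X=\ell^2$ or $\X=\ell^a(\ell^1)$ with $1\le a<2$. If $g\prec G$, then $\|g\|_{L^p(\X)}\ls\|G\|_{L^p(\X)}$.
\end{lm}

\begin{proof}
We first prove the inequality with some exponent $b>p$ in place of $p$. For $\X=\ell^2$ it is immediate with $b=2$. For $\X=\ell^a(\ell^1)$ take $\max\{1,p\}<b<2$. If $h_k\ge0$, the Cauchy--Schwarz inequality on each cube gives
$$
\int|g_{k,\la}|h_k\le\int G_{k,\la}M_2h_k .
$$
Since $a',b'>2$, the claim follows from duality and \eqref{FS}.

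Now let $\mathcal G=\|G\|_\X$, and let $\mathcal G_\nu$ be the $\X$-norm of the part of $G$ with $\la-k\ge\nu$. This function is constant on the cubes of $\D_\nu$ and is nonincreasing in $\nu$. For $\al>0$, multiply $g_{k,\la}$ and $G_{k,\la}$ by the characteristic function of $\{\mathcal G_{\la-k}\le\al\}$ to obtain $g^\al\prec G^\al$. Then $\|G^\al\|_\X\le\min\{\al,\mathcal G\}$, and $g^\al=g$ on $\{\mathcal G\le\al\}$. Thus
$$
|\{\|g\|_\X>\al\}|\ls|\{\mathcal G>\al\}|+\al^{-b}\int\min\{\al,\mathcal G\}^b .
$$
Multiply by $\al^{p-1}$ and integrate in $\al$.
\end{proof}

The next definition allows us to include factors in $L^\nf$. Given sets $E_Q\subset Q$, one for each dyadic cube, let $G^E_{k,\la}=G_{k,\la}\sum_{Q\in\D_{\la-k}}\chi_{E_Q}$. For adapted $G$ and any of the above sequence spaces $\X$, put
$$
[G]_{p,\X}=\|G\|_{L^p(\X)}\quad(p<\nf),\qquad[G]_{\nf,\X}=\inf_E\|G^E\|_{L^\nf(\X)},
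$$
where the infimum is over all choices with $|E_Q|\ge(1-\frac1{2m})|Q|$.

\begin{lm}\label{hold}
Let $1/p=\sum_{j=1}^m1/p_j>0$ and $1\le v<\nf$, and let $\X=\ell^v$ or $\X=\ell^v(w)$. Suppose that $\|z^1\cdots z^m\|_\X\le\prod_j\|z^j\|_{\X_j}$ for numerical sequences $z^j$. Then adapted families satisfy
$$
\|G^1\cdots G^m\|_{L^p(\X)}\ls\prod_j[G^j]_{p_j,\X_j}.
$$
\end{lm}

\begin{proof}
Intersect nearly optimal sets for the indices with $p_j=\nf$. This gives sets $E_Q$ with $|E_Q|\ge|Q|/2$. For $G=G^1\cdots G^m$ and $t<\min\{1,p\}$ we have $G_{k,\la}\ls M_t(G^E_{k,\la})$. Apply \eqref{FS} and then H\"older's inequality.
\end{proof}

\begin{lm}\label{sub}
Let $0<t\le2$ and $t<p\le\nf$. Then
$$
[\{\A^t_{k,\la}f_k^*\}]_{p,\X}\ls\|f\|_{H^p}
$$
for $\X=\ell^\nf$. If $\phi$ is annular, this also holds for $\X=\ell^2(w)$, uniformly in the weight $w$, and for $\X=\ell^a(\ell^\nf)$ with $a>2$.
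\end{lm}

\begin{proof}
Since $\A^t_{k,\la}F\ls M_tF$, the first assertion follows from \eqref{H1}. For the other two spaces and $p<\nf$ we claim that
\begin{equation}\label{AF}
\|\{\A^t_{k,\la}F_k\}\|_{L^p(\X)}\ls\|\{F_k\}\|_{L^p(\ell^2)}.
\end{equation}
This follows from \eqref{FS} unless $t=2$ and $\X=\ell^2(w)$. In that case $p>2$, and we use $\int(\A^2_{k,\la}F_k)^2h\ls\int|F_k|^2Mh$ for $0\le h\in L^{(p/2)'}$. Together with \eqref{H2}, this proves the lemma for $p<\nf$.

Let now $\|f\|_{L^\nf}=1$ and $G_{k,\la}=\A^t_{k,\la}f^*_k$. Fix a dyadic cube $Q$. If $2^{-k}\le\ell(Q)$, then $(f\chi_{(7Q)^c})^*_k\ls(2^k\ell(Q))^{-1}$ on $5Q$. Applying \eqref{H2} to $f\chi_{7Q}$, we get
$$
\Big\|\Big(\sum_{2^{-k}\le\ell(Q)}(f^*_k)^2\Big)^{1/2}\Big\|_{L^4(5Q)}\ls|Q|^{1/4}.
$$
Let $\mathcal G_Q$ be the $\X$-norm of the part of $G$ with $2^{\la-k}\le\ell(Q)$. By \eqref{AF}, $\|\mathcal G_Q\|_{L^4(Q)}\ls|Q|^{1/4}$. Hence $E_Q=\{x\in Q:\mathcal G_Q(x)\le C\}$ has the required measure if $C$ is large. Given $x$, consider the largest cube $Q$ of the relevant generations for which $x\in E_Q$, if there is one. It shows that $\|G^E(x)\|_\X\le\mathcal G_Q(x)\le C$.
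\end{proof}

\section{The main lemmas}

We begin with the estimate for a single scale.

\begin{lm}\label{young}
Let $1<r\le\nf$ and $1\le u_1,\dots,u_m\le r$, with
\begin{equation}\label{u}
\frac1{u_1}+\cdots+\frac1{u_m}=\frac mr+\frac1{\rho'}.
\end{equation}
Then $\|T_\tau(F_1,\dots,F_m)\|_{L^{\rho'}}\le\|\tau\|_{L^r}\prod_{j=1}^m\|\wh F_j\|_{L^{u_j'}}$.
\end{lm}

\begin{proof}
By H\"older's inequality,
$$
\Big|\int T_\tau(F_1,\dots,F_m)F_0\,dx\Big|\le\|\tau\|_{L^r}\Big(|\wh F_0|^{r'}*\cdots*|\wh F_m|^{r'}(0)\Big)^{1/r'}.
$$
Put $u_0=\rho$. The exponents $u_j'/r'$, $0\le j\le m$, are at least $1$, and by \eqref{u} their reciprocals add up to $m$. So Young's inequality bounds the last factor by $\prod_{j=0}^m\|\wh F_j\|_{L^{u_j'}}$. Finally, $\|\wh F_0\|_{L^{\rho'}}\le\|F_0\|_{L^\rho}$.
\end{proof}

Let $\zeta_Q$ be translates and dilates of a fixed smooth function, with $\zeta_Q=1$ on $4Q$ and $\zeta_Q=0$ off $5Q$. For $1\le u\le\nf$ define the adapted family
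$$
\F^u_{k,\la}f(x)=|Q|^{-1/u}\big\|\wh{\zeta_Qf_k}\big\|_{L^{u'}},\qquad x\in Q\in\D_{\la-k}.
$$
If $u>2$ and $\delta\ge1/\ell(Q)$, then H\"older's inequality and Plancherel's identity give
\begin{equation}\label{bern}
\big\|\wh{\zeta_Qh}\big\|_{L^{u'}}\ls\delta^{n(1/2-1/u)}\|D_\delta h\|_{L^2(5Q)}.
\end{equation}
It follows that, for every $u$,
\begin{equation}\label{FA}
\F^u_{k,\la}f\ls2^{\la n(1/t-1/u)}\A^t_{k,\la}f_k^*,\qquad0<t\le\min\{u,2\}.
\end{equation}
Indeed, by dilation we may take $k=0$. By the Hausdorff--Young inequality or \eqref{bern}, $\|\wh{\zeta_Qf_0}\|_{L^{u'}}\ls\|f_0^*\|_{L^{\min\{u,2\}}(5Q)}$. The last norm is at most $\|f_0^*\|_{L^t(5Q)}$, because $f_0^*$ is constant on unit cubes.

For $f\in H^p$, Lemma~\ref{sub} controls the averages in \eqref{FA} only if $t<p$. At the endpoint we need a substitute for $t=p$. The following lemma is used only to reach values $q>1$ in Theorem~\ref{Bes}.

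\begin{lm}\label{tree}
Let $b>1$. Suppose that positive masses $\mu_\iota$, with finite sum $\mu$, are placed at points $x_\iota\in\R^n$, and set $y(Q)=(\sum_{x_\iota\in Q}\mu_\iota^b)^{1/b}$. Then every finitely supported sequence $d_\nu\ge0$ satisfies
$$
\Big\|\sum_\nu d_\nu\sum_{Q\in\D_\nu}\Big(\frac{y(Q)}{|Q|}\Big)^{1/2}\chi_Q\Big\|_{L^2}^2\ls\mu\|d\|_{\ell^2}^2 .
$$
\end{lm}

\begin{proof}
Write the function as $U=\sum_Qz_Q\chi_Q$. Since $\sum_{Q\in\D_\nu}y(Q)\le\mu$, it lies in $L^2$. We consider only cubes with $y(Q)>0$ whose generation belongs to a fixed finite interval containing the support of $d$.

Call $Q$ a \emph{head} if it has the largest size or if $y(Q)^b\le\frac12y(\tilde Q)^b$, where $\tilde Q$ is its parent. Since $y^b$ is additive, at most one child of a cube is not a head. So the cubes split into chains $T=T^0\supset T^1\supset\cdots$, where $T$ is a head and $T^{l+1}$ is the child of $T^l$ that is not a head. If $T\subsetneq T'$ are heads, then $y(T')^b\ge2y(T)^b$. Summing a geometric series gives
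\begin{equation}\label{heads}
\sum_{T\text{ head}}y(T)=\sum_\iota\mu_\iota\sum_{T\ni x_\iota}\Big(\frac{\mu_\iota}{y(T)}\Big)^{b-1}\ls\mu .
\end{equation}

We have $\|U\|_{L^2}^2\le2\sum_{Q'\subset Q}z_Qz_{Q'}|Q'|$. If $Q\in\D_\nu$ and $Q'\in\D_{\nu-l}$ lie in the same chain, the summand is at most $2^{-ln/2}d_\nu d_{\nu-l}\,y(Q)$, and $Q$ and $l$ determine $Q'$. These pairs contribute at most $C\mu\|d\|^2_{\ell^2}$.

For each remaining pair, the head of the chain of $Q'$ is contained in $Q$. So these pairs contribute at most $\int UH$, where
$$
H=\sum_{T\text{ head}}\sum_{l\ge0}z_{T^l}\frac{|T^l|}{|T|}\chi_T\le\sum_\nu\Big(\sum_{l\ge0}2^{-ln/2}d_{\nu-l}\Big)\sum_{\substack{T\in\D_\nu\\ T\text{ head}}}\Big(\frac{y(T)}{|T|}\Big)^{1/2}\chi_T .
$$
By the Cauchy--Schwarz inequality in $\nu$ and \eqref{heads}, $\|H\|^2_{L^2}\ls\mu\|d\|^2_{\ell^2}$. Thus $\|U\|^2_{L^2}\ls\mu\|d\|^2_{\ell^2}+\mu^{1/2}\|d\|_{\ell^2}\|U\|_{L^2}$, which proves the lemma.
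\end{proof}

\begin{lm}\label{crit}
Let $0<p\le2$ and $1\le u\le\nf$ with $u>p$, and let $\|f\|_{H^p}\le1$. Let $v\in\{2,\nf\}$, where $v=2$ is allowed only if $\phi$ is annular. There are $\kappa=\kappa(n,p,u)>0$ and adapted families $X,Y$ such that
$$
2^{-\la n(1/p-1/u)}\F^u_{k,\la}f\ls2^{-\kappa\la}X_{k,\la}+Y_{k,\la}
$$
and
\begin{equation}\label{XY}
\sup_\la\|\{X_{k,\la}\}_k\|_{L^p(\ell^v)}\ls1,\qquad\sum_k\sup_\la\|Y_{k,\la}\|^p_{L^p}\ls1 .
\end{equation}
If $1<p<2$, then moreover, for all $c_{k,\la}\ge0$,
\begin{equation}\label{Yc}
\sum_k\Big\|\sum_\la c_{k,\la}Y_{k,\la}\Big\|^p_{L^p}\ls\sup_k\sum_\la c_{k,\la}^p .
\end{equation}
\end{lm}

\begin{proof}
\emph{The case $p=2$.} Let $\kappa=n(1/2-1/u)$. Write
$$
f_k=S_{k-\la}f_k+\sum_{l=0}^\la h_{k,l},
$$
where $h_{k,0}=f_k-S_kf_k$ and $h_{k,l}=(S_{k-l+1}-S_{k-l})f_k$ for $l\ge1$. Apply \eqref{bern} to the first term with $\delta=2^{k-\la}$ and to $h_{k,l}$ with $\delta=2^{k-l}$. For $Q\in\D_{\la-k}$ we have $D_{2^{k-\la}}S_{k-\la}f_k\ls\inf_QMf_k$ on $5Q$. So we may take, on $Q$,
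$$
X_{k,\la}=\inf_QMf_k,\qquad Y_{k,\la}=\sum_{l\ge0}2^{-\kappa l}\A^2_{k,\la}(D_{2^{k-l}}h_{k,l}).
$$
The bound for $X$ follows from \eqref{FS}--\eqref{H2}. The bound for $Y$ follows from
$$
\|Y_{k,\la}\|_{L^2}\ls\sum_{l\ge0}2^{-\kappa l}\|\wh f\,\|_{L^2(|\xi|\approx2^{k-l})}.
$$

\emph{The case $p<2$.} Let $t=\min\{u,2\}>p$ and $\kappa=n(1/p-1/t)$. By \eqref{FA} it suffices to decompose $2^{-\kappa\la}\A^t_{k,\la}f_k^*$. Put
$$
N=\|\{f_i^*\}_{i\in\Z}\|_{\ell^v},\qquad N_k=\|\{f_i^*\}_{i\le k}\|_{\ell^v}.
$$
Then $\|N\|_{L^p}\ls1$, $f_k^*\le N_k\le N$, and $N_k$ is constant on the cubes of $\D_{-k}$. For $Q\in\D_{\la-k}$ let $a_Q$ be the largest of the numbers $\inf_{Q'}N$, where $Q'\in\D_{\la-k}$ and $Q'\subset5Q$. On $Q$ define
$$
X_{k,\la}=\A^t_{k,\la}\big(f_k^*\chi_{\{N_k\le2a_Q\}}\big),\qquad Y_{k,\la}=2^{-\kappa\la}\A^t_{k,\la}\big(f_k^*\chi_{\{N_k>2a_Q\}}\big).
$$

Let $\Omega_\al=\{N>\al\}$ and $\Omega_\al^*=\{M\chi_{\Omega_\al}\ge5^{-n}\}$, so that $|\Omega^*_\al|\ls|\Omega_\al|$. If $a_Q>\al$, then $Q\subset\Omega_\al^*$. Hence
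$$
X_{k,\la}\ls\A^2_{k,\la}\big(f_k^*\chi_{\{N_k\le2\al\}}\big)\qquad\text{off }\Omega^*_\al .
$$
In particular $X_{k,\la}\ls\al$ off $\Omega_\al^*$, which gives the bound for $X$ when $v=\nf$. When $v=2$ we have $\sum_k(f_k^*)^2\chi_{\{N_k\le2\al\}}\le\min\{N,2\al\}^2$. So for each fixed $\la$,
$$
\big|\big\{\|\{X_{k,\la}\}_k\|_{\ell^2}>\al\big\}\big|\ls|\Omega_\al|+\al^{-2}\int\min\{N,\al\}^2 .
$$
Since $p<2$, integration against $\al^{p-1}d\al$ gives the bound for $X$.

We turn to $Y$. Let $\mathcal W_i$ be the collection of maximal dyadic cubes in $\Omega_{2^i}$. Fix $Q\in\D_{\la-k}$, and suppose that $N_k>2a_Q$ on a cube $P\in\D_{-k}$ contained in $5Q$. Choose $i$ with $2^i<N_k\le2^{i+1}$ on $P$. Then $2^i>a_Q$, and $P\subset W$ for some $W\in\mathcal W_i$. Let $Q'\subset5Q$ be the cube of $\D_{\la-k}$ containing $P$. It is not contained in $W$, since $\inf_{Q'}N\le a_Q<2^i$. So $W\subset Q'$. It follows that on $Q$,
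\begin{equation}\label{Y1}
Y_{k,\la}\le2^{-\kappa\la}|Q|^{-1/t}\Big(\sum_i\sum_{\substack{W\in\mathcal W_i,\ W\subset5Q\\ \ell(W)\ge2^{-k}}}2^{(i+1)t}|W|\Big)^{1/t}.
\end{equation}
For fixed $k$ and each pair $(i,W)$ with $W\in\mathcal W_i$ and $\ell(W)\ge2^{-k}$, place the mass
$$
\big(2^{-\kappa k}2^{i+1}|W|^{1/t}\big)^p=2^{(i+1)p}|W|\,(2^k\ell(W))^{-\kappa p}
$$
at the center of $W$. Let $\mu(k)$ be the total mass, and define $y_k(Q)$ as in Lemma~\ref{tree} with $b=t/p$. Summing in $k$ first, we find
$$
\sum_k\mu(k)\ls\sum_i2^{ip}|\Omega_{2^i}|\ls1 .
$$
Since $2^{-\kappa\la}|Q|^{-1/t}=2^{-\kappa k}|Q|^{-1/p}$, estimate \eqref{Y1} implies
$$
Y_{k,\la}\le\sum_{Q\in\D_{\la-k}}\Big(\frac{y_k(Q)}{|Q|}\Big)^{1/p}\chi_{5Q}.
$$
Therefore $\|Y_{k,\la}\|^p_{L^p}\ls\mu(k)$, and \eqref{XY} is proved.

Finally, let $1<p<2$. For numbers $z_Q\ge0$, duality and the inequality $\int_{5Q}|h|\le5^n\int_QMh$ give
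$$
\Big\|\sum_Qz_Q\chi_{5Q}\Big\|^p_{L^p}\ls\Big\|\sum_Qz_Q\chi_Q\Big\|^p_{L^p}\le\Big\|\sum_Qz_Q^{p/2}\chi_Q\Big\|^2_{L^2}.
$$
Lemma~\ref{tree} with $d_{\la-k}=c_{k,\la}^{p/2}$ now yields $\|\sum_\la c_{k,\la}Y_{k,\la}\|^p_{L^p}\ls\mu(k)\sum_\la c_{k,\la}^p$. This proves \eqref{Yc}.
\end{proof}

\section{The proof of sufficiency in Theorem \ref{Bes}}

Recall that $p<2$. By \eqref{emb}, when $s>s_*$ we may lower $s$ slightly and take $q=1$. Thus there are two cases:
\begin{enumerate}
\item[(i)] $q\le1$, $s\ge s_*$, and either $s>s_0$ or $J=\emptyset$;
\item[(ii)] $s=s_0$ and condition (b) holds.
\end{enumerate}
Assume that $\|\si\|_{[B^s_{r,q}]}=\|f_j\|_{H^{p_j}}=1$. Put
$$
\si_{k,\la}=\Delta_\la\big(\si(2^k\cdot)\wh\Psi\big),\qquad c_{k,\la}=2^{\la s}\|\si_{k,\la}\|_{L^r},
$$
so that $\|\{c_{k,\la}\}_\la\|_{\ell^q}\le1$ for every $k$.

Take a smooth partition of unity on $\R^n$ whose supports have small diameter. On the support of $\wh\Psi$, the function $1$ is then a finite sum of products $\phi_1(\xi_1)\cdots\phi_m(\xi_m)$ whose supports meet that of $\wh\Psi$. Fix one such product. Define $f_{j,k}$, $f_{j,k}^*$, and $\F^u_{k,\la}f_j$ using $\phi_j$, and put
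$$
g_{k,\la}=T_{\si_{k,\la}(2^{-k}\cdot)}(f_{1,k},\dots,f_{m,k}).
$$
Summing over $\la$, over $k$, and over the products recovers $T_\si(f_1,\dots,f_m)$ pointwise. By Fatou's lemma it suffices to bound finite sums $\sum_{k,\la}g_{k,\la}$ uniformly in $L^p$.

At least one $\phi_j$ is annular. In the \emph{diagonal} case at least two are. We then put $v=1$, and $v_j=2$ for exactly two annular indices. In the \emph{off-diagonal} case only one is annular. We then put $v=2$, and $v_j=2$ for this index. In both cases all other $v_j$ are $\nf$, so $\sum_j1/v_j=1/v$. In the off-diagonal case the non-annular $\phi_j$ are supported close to the origin, so $\wh g_{k,\la}$ is supported where $|\xi|\approx2^k$. By the triangle inequality or \eqref{H3},
\begin{equation}\label{red}
\Big\|\sum_{k,\la}g_{k,\la}\Big\|_{L^p}\ls\|g\|_{L^p(\ell^v(\ell^1))}.
\end{equation}

We next choose exponents. For $1\le j\le m$ let
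$$
\frac1{t_j}=\max\Big\{\frac1{p_j},\frac1\rho\Big\}+\frac{s-s_0}{mn}.
$$
Then $t_j\le\rho$, and $\sum_j1/t_j=s/n+1/\rho'$ by \eqref{s0}. In case (i), $t_j<p_j$ for all $j$. In case (ii), $t_j<p_j$ for $j\notin J$, while $t_j=p_j<r$ for $j\in J$.

If some $t_i<1$, fix one such $i$, and put $1/u_i=1/r+1/\rho'\le1$ and $u_j=r$ for $j\ne i$. Otherwise put
$$
\frac1{u_j}=\frac{1-\theta}r+\frac\theta{t_j},\qquad\theta=\frac{1/\rho'}{1/\rho'+s/n-m/r}\in(0,1],
$$
and note that $\theta<1$ in case (ii). With either choice, \eqref{u} holds and $\max\{1,t_j\}\le u_j\le r$. In case (ii) we also have $u_j>p_j$ for all $j\in J$.

The kernel of $\si_{k,\la}(2^{-k}\cdot)$ is supported in the ball of radius $2^{\la-k}$ about the origin. So $g_{k,\la}$ does not change on $Q\in\D_{\la-k}$ when each $f_{j,k}$ is multiplied by $\zeta_Q$. Since $\rho'\ge2$, Lemma~\ref{young} shows that on $Q$,
\begin{align*}
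|Q|^{-1/2}\|g_{k,\la}\|_{L^2(Q)}&\le|Q|^{-1/\rho'}2^{kmn/r}\|\si_{k,\la}\|_{L^r}\prod_j|Q|^{1/u_j}\F^{u_j}_{k,\la}f_j\\
&=c_{k,\la}2^{\la(mn/r-s)}\prod_j\F^{u_j}_{k,\la}f_j .
\end{align*}
As $s-mn/r=n\sum_j(1/t_j-1/u_j)$, this means that
\begin{equation}\label{dom}
g\prec c\,G^1\cdots G^m,\qquad G^j_{k,\la}=2^{-\la n(1/t_j-1/u_j)}\F^{u_j}_{k,\la}f_j .
\end{equation}
By \eqref{FA}, the bounds of Lemma~\ref{sub} hold for $G^j$ whenever $t_j<p_j$.

For adapted $G$ define
$$
\Sz(G)=\sup\big\{\|h\|_{L^p(\ell^v(\ell^1))}:h\prec G\big\}.
$$
By \eqref{red} and \eqref{dom}, we must show that $\Sz(c\,G^1\cdots G^m)\ls1$. The functional $\Sz$ is monotone and homogeneous. Its power $\Sz^{\min\{1,p\}}$ is subadditive, since a family $h\prec G'+G''$ can be split in the ratio $G':G''$. By Lemma~\ref{stop},
\begin{equation}\label{S1}
\Sz(G)\ls\|G\|_{L^p(\ell^a(\ell^1))}\qquad\text{if }1\le a\le v\text{ and }a<2 .
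\end{equation}
Moreover, for every weight $w$ and every adapted $Z$,
\begin{equation}\label{S2}
\Sz(wZ)\ls\|Z\|_{L^p(\ell^v(w))}.
\end{equation}
For $v=1$ this is \eqref{S1}. For $v=2$ and $h\prec wZ$, we have $\|h\|_{\ell^2(\ell^1)}\le\|w^{-1/2}h\|_{\ell^2}$, with the terms where $w=0$ omitted. We then apply Lemma~\ref{stop} to $w^{-1/2}h\prec w^{1/2}Z$.

\medskip
\noindent\emph{Case (i).} Here $c$ is a weight. By \eqref{S2} and Lemmas~\ref{hold} and~\ref{sub},
$$
\Sz(c\,G^1\cdots G^m)\ls\prod_j[G^j]_{p_j,\ell^{v_j}(c)}\ls1 .
$$

\medskip
\noindent\emph{Case (ii).} For $j\in J$, Lemma~\ref{crit} with the exponents $p_j,u_j,v_j$ gives $G^j\ls2^{-\kappa\la}X^j+Y^j$, for a common $\kappa>0$. We insert this bound and expand the product.

A term containing some $X^j$ is at most $2^{-\kappa\la}Z^1\cdots Z^m$, where $Z^j\in\{X^j,Y^j\}$ for $j\in J$ and $Z^j=G^j$ otherwise. Let $w^l$ be the weight that equals $1$ for $\la=l$ and $0$ elsewhere. Then $[Z^j]_{p_j,\ell^{v_j}(w^l)}\ls1$ uniformly in $l$, by \eqref{XY} and Lemma~\ref{sub}. For $Y^j$ we use here that $p_j\le2\le v_j$. By \eqref{S2} and Lemma~\ref{hold}, $\Sz(w^lZ^1\cdots Z^m)\ls1$. The factor $2^{-\kappa l}$ allows us to sum over $l$.

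It remains to estimate $\Sz(cYZ)$, where $Y=\prod_{j\in J}Y^j$ and $Z=\prod_{j\notin J}G^j$. Write $a=p_J$ and $1/b=1/p-1/a$. By H\"older's inequality, \eqref{XY}, and Lemma~\ref{sub},
\begin{equation}\label{YZ}
\sum_k\sup_\la\|Y_{k,\la}\|^a_{L^a}\ls1,\qquad\|Z\|_{L^b(\ell^\nf)}\ls1 .
\end{equation}

If $a\le1$, then $q\le a$, and so
$$
\|cY\|^a_{L^a(\ell^1)}\le\sum_{k,\la}c^a_{k,\la}\|Y_{k,\la}\|^a_{L^a}\ls1 .
$$
Hence $\|cYZ\|_{L^p(\ell^1)}\ls1$, and \eqref{S1} finishes the proof.

If $a>1$, then $J$ has only one element, say $J=\{1\}$, and $a=p_1$. In the diagonal case we fix an annular index $i\ne1$.

Suppose that $1<a<2$. Since $q\le a$, \eqref{Yc} gives $\|cY\|_{L^a(\ell^a(\ell^1))}\ls1$. In the off-diagonal case we conclude by \eqref{YZ} and \eqref{S1}. In the diagonal case, \eqref{S1} and Lemma~\ref{hold} give
$$
\Sz(cYZ)\ls\|cY\|_{L^a(\ell^a(\ell^1))}\,[G^i]_{p_i,\ell^{a'}(\ell^\nf)}\prod_{j\ne1,i}[G^j]_{p_j,\ell^\nf},
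$$
which is bounded by Lemma~\ref{sub} because $a'>2$.

Suppose finally that $a=2$. Then $q\le1$, so $c$ is a weight, and $[Y]_{2,\ell^2(c)}\ls1$ by \eqref{YZ}. Apply \eqref{S2} and Lemma~\ref{hold}, using $\ell^2(c)$ for $Y$ and, in the diagonal case, for $G^i$, and $\ell^\nf$ for the other factors. Lemma~\ref{sub} again gives $\Sz(cYZ)\ls1$. \qed

\section{Necessary Conditions}

In this section $p<2$ and, until the last two proofs, $B=B^s_{r,q}$ is admissible. Fix $b\in\R^n$ with $|b|=10m$. Fix also an odd function $\varphi$ with $\wh\varphi\in C_0^\nf(\{1/2<|\xi|<1\})$ and $\|\varphi\|_{L^2}=1$.

For $R\ge1$, call $\tau$ an \emph{$R$-block} if $\|\partial^\beta\tau\|_{L^r}\le C_\beta R^{|\beta|-s}$ for all $\beta$. In this case
$$
2^{\la s}\|\Delta_\la\tau\|_{L^r}\ls\min\{2^\la/R,\,R/2^\la\}^s ,
$$
and so $\|\tau\|_B\ls1$. If the $\tau_l$ are $2^l$-blocks supported in a fixed compact subset of $\R^{mn}\setminus\{0\}$, the same bound gives
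\begin{equation}\label{blocks}
\Big\|\sum_{l=1}^N\pm\tau_l\Big\|_{[B]}\ls N^{1/q}.
\end{equation}

\begin{prop}\label{N1}
If $s=mn/r$ or $s=(m-1)n/2$, then $q\le1$.
\end{prop}

\begin{proof}
Let $s=mn/r$. Then $\tau_l(\vec\xi\,)=\eta(2^l(\xi_1-b,\dots,\xi_m-b))$ is a $2^l$-block. Take $\si=\sum_{l=1}^N\tau_l$ and $f_j(x)=e^{2\pi ib\cdot x}\varphi(x/L)$. For large $L$ we have $T_\si(f_1,\dots,f_m)=Nf_1\cdots f_m$, and $\|f_j\|_{H^{p_j}}\ls L^{n/p_j}$ by \eqref{H3}. Thus $N\ls N^{1/q}$.

Now let $s=d/2$, where $d=(m-1)n$, and write $e(t)=e^{2\pi it}$. Parametrize the lattice
$$
V=\{\vec y\in(\Z^n)^m:y_1+\cdots+y_m=0\}
$$
by $y'=(y_1,\dots,y_{m-1})\in\Z^d$. On $V$ we have $|\vec y\,|^2=y'\cdot Ay'$, with $A$ a positive definite symmetric integer matrix. Take $0\le\omega\in C_0^\nf(\R^d)$ equal to $1$ on the unit ball, and put
$$
K_R(\vec\xi\,)=R^{-d}\sum_{\vec y\in V}\omega(y'/R)\,e\big(-\sqrt2\,|\vec y\,|^2-\vec y\cdot\vec\xi\,\big).
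$$
Weyl differencing and Poisson summation give
\begin{align*}
|K_R|^2&\le R^{-2d}\sum_{h\in\Z^d}\Big|\sum_{y'\in\Z^d}\omega\Big(\frac{y'+h}R\Big)\omega\Big(\frac{y'}R\Big)e(-2\sqrt2\,Ah\cdot y')\Big|\\
&\ls R^{-d}\sum_{|h|\le CR}\big(1+R\operatorname{dist}(2\sqrt2\,Ah,\Z^d)\big)^{-d-1}.
\end{align*}
Since $\operatorname{dist}(\sqrt2\,z,\Z)\gtrsim1/|z|$ for nonzero integers $z$, the points $2\sqrt2\,Ah$ with $|h|\le CR$ are $c/R$-separated in $\R^d/\Z^d$. So the last sum is bounded, and $|K_R|\ls R^{-s}$. The same argument, with $\omega$ multiplied by a polynomial, gives $|\partial^\beta K_R|\ls R^{|\beta|-s}$.

Choose $\wh\vartheta\in C_0^\nf(\R^n\setminus\{0\})$ whose integer translates add up to $1$. Then $\vartheta(0)=1$ and $\vartheta=0$ on $\Z^n\setminus\{0\}$. Let $\Theta\in C_0^\nf(\R^{mn}\setminus\{0\})$ equal $1$ on $(\operatorname{supp}\wh\vartheta)^m$, and set
$$
\si=\Theta\sum_{l=1}^NK_{2^l},\qquad f(x)=\sum_{z\in\Z^n,\ |z|\le2L}e(\sqrt2\,|z|^2)\,\vartheta(x-z).
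$$
Then $\|\si\|_{[B]}\ls N^{1/q}$ by \eqref{blocks}, and $\|f\|_{H^{p_j}}\ls L^{n/p_j}$. For $\vec y\in V$ we have $\sum_j|x-y_j|^2=m|x|^2+|\vec y\,|^2$. So if $L$ is much larger than $2^N$, then for $x\in\Z^n$ with $|x|\le L$,
$$
|T_\si(f,\dots,f)(x)|=\sum_{l=1}^N2^{-ld}\sum_{y'\in\Z^d}\omega(2^{-l}y')\gtrsim N .
$$
The Fourier transform of $T_\si(f,\dots,f)$ is supported in a fixed ball. By the Plancherel--P\'olya inequality, the $L^p$ norm of this function controls its $\ell^p(\Z^n)$ norm, so it is at least $cNL^{n/p}$. Again $N\ls N^{1/q}$.
\end{proof}

\begin{prop}\label{N2}
If $s=s_0$ and $J\ne\emptyset$, then $q\le p_J$ and $s_0\ne mn/r$. If in addition $s_0>mn/r$, then $p_j\ne r$ for all $j\in J$.
\end{prop}

\begin{proof}
For $R\ge1$ define $\ga_R$ by
$$
\ga_R(x)=\varphi(x/R)\quad\text{if }r\le2,\qquad\wh\ga_R(\xi)=R^{n/2}e^{iR|\xi|^2}\wh\varphi(\xi)\quad\text{if }r>2 .
$$
Then $\|\ga_R\|^2_{L^2}=R^n$ and $\|\partial^\beta\wh\ga_R\|_{L^r}\ls R^{|\beta|+n/\rho'}$. With $\langle x\rangle=1+|x|$ we also have
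$$
|\ga_R(x)|\ls\min\big\{\langle x\rangle/R,\ (R/\langle x\rangle)^{n+1}\big\}.
$$
For $r\le2$ this holds because $\varphi(0)=0$. For $r>2$ it follows from stationary phase when $|x|\approx R$ and from integration by parts otherwise. Consequently,
\begin{equation}\label{gam}
\Big\|\sum_{l=1}^N2^{-ln/t}|\ga_{2^l}|\Big\|_{L^t}\ls N^{1/t},\qquad\Big\|\max_{1\le l\le N}2^{-ln/p}|\ga_{2^l}|\Big\|_{L^p}\gtrsim N^{1/p},
\end{equation}
where $1<t\le\nf$. Indeed, the first sum is at most $C\langle x\rangle^{-n/t}\min\{1,2^N/\langle x\rangle\}$. For the second bound, half of $\int|\ga_R|^2$ comes from $\delta R\le|x|\le R/\delta$ if $\delta$ is a small constant. As $\ga_R$ is bounded and $p<2$, the integral of $|\ga_R|^p$ over this annulus is at least $cR^n$. The annuli with $R=2^l$ have bounded overlap.

We may assume that $1\in J$. Let $\wh\psi\in C_0^\nf(B(b,2m))$ equal $1$ on $B(b,m)$. For $j\ge2$, let $R_j=1$ if $p_j<\rho$ and $R_j=R$ if $p_j>\rho$, and let $R_j\in[1,R]$ be arbitrary if $p_j=\rho$. Our basic example is
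\begin{gather*}
\tau(\vec\xi\,)=R^{-n/p}\,\wh\ga_R(\xi_1+\cdots+\xi_m-b)\prod_{j=2}^mR_j^{n/p_j-n}\,\overline{\wh\ga_{R_j}(\xi_j)},\\
f_1=\psi,\qquad f_j=R_j^{-n/p_j}\ga_{R_j}\quad(j\ge2).
\end{gather*}
On the support of $\tau$ we have $|\xi_1-b|\le m$, and $|\xi_j|\le1$ for $j\ge2$. Taking $\xi_1+\cdots+\xi_m$ as a new variable, we find that $|T_\tau(f_1,\dots,f_m)|=R^{-n/p}|\ga_R|$ and
$$
\|\partial^\beta\tau\|_{L^r}\ls R^{|\beta|+n/\rho'-n/p}\prod_{j=2}^mR_j^{n/p_j-n/\rho}=R^{|\beta|-s_0}.
$$
So $\tau$ is an $R$-block.

In each of the three steps below we use this example to produce $\si_l$ and $f_{j,l}$, $1\le l\le N$, with
$$
|T_{\si_l}(f_{1,l},\dots,f_{m,l})|=2^{-ln/p}|\ga_{2^l}|.
$$
Put $C_0=\max_\pm\|\sum_l\pm\si_l\|_{[B]}$. If $f_{j,l}$ does not depend on $l$, let $C_j$ be its $H^{p_j}$ norm. Otherwise let $C_j=\max_\pm\|\sum_l\pm f_{j,l}\|_{H^{p_j}}$. Apply \eqref{adm} to these fixed functions and these sums, with independent random signs in each sum. By the multiple Khintchine inequality, the $p$th moment of the output at a point controls the $p$th power of each coefficient in its expansion in the signs. Hence \eqref{gam} gives
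\begin{equation}\label{test}
N^{1/p}\ls C_0C_1\cdots C_m .
\end{equation}
For $j\notin J$ we will always have $|f_{j,l}|=2^{-ln/p_j}|\ga_{2^l}|$. Since $p_j>1$ for these $j$, \eqref{gam} gives $C_j\ls N^{1/p_j}$.

\emph{Step 1.} Take $R=2^l$, and $R_j=1$ for $j\in J$. Then $C_j\ls1$ for $j\in J$, and $C_0\ls N^{1/q}$ by \eqref{blocks}. So \eqref{test} gives $q\le p_J$.

\emph{Step 2.} Suppose that $s_0=mn/r$. Choose $i\in\{1,\dots,m\}\setminus J$ if this set is nonempty, and $i=1$ otherwise. In the example of Step 1, translate the $l$th symbol by $2^lb$ in the variable $\xi_i$, and multiply $f_{i,l}$ by $e(2^lb\cdot x)$. The new symbol $\si_l$ is supported where $|\vec\xi\,|\approx2^l$. Since $s=mn/r$, the function $\si_l(2^l\cdot)$ is a $4^l$-block. Therefore $C_0\ls1$.

If $i\notin J$, the bounds for $C_1,\dots,C_m$ are unchanged, and \eqref{test} gives $N^{1/p_J}\ls1$. If $J=\{1,\dots,m\}$, then $C_1\ls N^{1/2}$ by \eqref{H3}, and \eqref{test} gives $N^{1/p}\ls N^{1/2}$. Both are false for large $N$.

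\emph{Step 3.} Suppose that $s_0>mn/r$ and that $p_j=r$ for some $j\in J$. Then $r=\rho\le2$, and by \eqref{s0} some other exponent is smaller than $r$. We may assume that $p_1<r=p_m$. Take $R=4^l$, $R_m=2^l$, and $R_j=1$ for the other $j\in J$. Then dilate, setting
$$
\si_l=\tau(2^{-l}\cdot),\qquad f_{j,l}=2^{ln/p_j}f_j(2^l\cdot).
$$
Since $\ga_R=\varphi(\cdot/R)$, the output and the inputs with $j\notin J$ have the moduli stated above. Also $f_{m,l}=\varphi$ for every $l$, so $C_m\ls1$. As in Step 2, $C_0\ls1$. For $j\in J\setminus\{m\}$ we have $C_j\ls N^{1/p_j}$, by \eqref{H3} and $p_j\le2$. Now \eqref{test} reads $N^{1/p}\ls N^{1/p-1/r}$, which is false for large $N$.
\end{proof}

\begin{proof}[Proof of necessity in Theorem~\ref{Bes}]
By \eqref{emb}, $B^{s'}_{r,\nf}$ is admissible for all $s'>s$. The two propositions, applied to these spaces, show that $s\ge mn/r$, that $s\ge(m-1)n/2$, and that $s\ge s_0$ if $J\ne\emptyset$. If $J=\emptyset$, then \eqref{s0} gives $s_0=(m-1)n/2$ for $r>2$ and $s_0<mn/r$ for $r\le2$. Thus $s\ge s_*$ in all cases.

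Let $s=s_*$. If $s_0<mn/r$ or $J=\emptyset$, then $s$ equals $mn/r$ or $(m-1)n/2$, and Proposition~\ref{N1} gives (a). Otherwise $s=s_0\ge mn/r$ and $J\ne\emptyset$. Proposition~\ref{N2} then gives all of (b) except the bound $q\le1$ for $p_J=2$. In that case $\rho=2$ and $p_1,\dots,p_m\ge2$, so $s=(m-1)n/2$ and Proposition~\ref{N1} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Sob}]
Sufficiency follows from \eqref{emb} and Theorem~\ref{Bes}. If $L^r_s$ is admissible, then so is $B^s_{r,\rho}$, and hence $s\ge s_*$. Suppose that $s=s_*$. Since $\rho>1$, condition (b) must hold with $\rho\le p_J<2$. But then $J=\{j\}$ and $p_j=\rho=r$, which (b) excludes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Lor}]
Let $r=mn/s<u<\nf$. By Bernstein's inequality, $L^t\subset B^{mn/u-mn/t}_{u,\nf}$ for $1<t<u$. Real interpolation between two values of $t$ on either side of $r$ gives $L^{r,1}\subset B^{mn/u-s}_{u,1}$, that is, $L^{r,1}_s\subset B^{mn/u}_{u,1}$. If $s>s_0(r)$, then $mn/u>s_0(u)$ for $u$ close to $r$, and Theorem~\ref{Bes}(a) applies.

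Conversely, let $L^{r,1}_s$ be admissible. Since $\|\si\|_{[L^{r,1}_s]}\ls\|\si\|_{[L^u_s]}$ by \cite[(1.3)]{GP2}, Theorem~\ref{Sob} gives $s>s_0(u)$ for all $u>r$. If $r\ge2$, then $s_0(u)=s_0(r)$ and we are done. If $r<2$, we get $s\ge s_0(r)$, and equality would force $J\ne\emptyset$.

Step 2 of the proof of Proposition~\ref{N2} excludes this last case. Indeed, the bound for $\|\partial^\beta\tau\|_{L^r}$ there is obtained from $\|\partial^\beta\tau\|_{L^\nf}|\operatorname{supp}\tau|^{1/r}$, so it holds in $L^{r,1}$ too. Since $\|h\|_{L^{r,1}_s}\ls\sum_\la2^{\la s}\|\Delta_\la h\|_{L^{r,1}}$, we still have $C_0\ls1$, and we reach the same contradiction.
\end{proof}

\end{document}
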